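# The field of logarithmic transseries is model complete, decidable and distal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ordered valued differential field $\mathbb T_{\log}$ of logarithmic transseries is model complete, as conjectured by Gehret. We give a complete recursive axiomatization of its theory, determine the structure induced on its constants and its value group, and show that it is distal.

## 1. Introduction

Let $\ell_0=x$, $\ell_{n+1}=\log \ell_n$ and $\mathfrak L_n=\ell_0^{\mathbb R}\cdots\ell_n^{\mathbb R}$. The field of logarithmic transseries is the union of Hahn fields
$$\mathbb T_{\log}=\bigcup_n\mathbb R[[\mathfrak L_n]].$$
We view it as a structure for the language $\{0,1,+,-,\cdot,\partial,\le,\preceq\}$ of ordered valued differential fields.

**Previous results.** Aschenbrenner, van den Dries and van der Hoeven [ADH] proved that the field $\mathbb T$ of logarithmic-exponential transseries is model complete, decidable and NIP. It is also distal [ACGZ]. These theorems do not apply to $\mathbb T_{\log}$, which is not Liouville closed. Tameness need not pass to natural subfields: the purely exponential transseries define $\mathbb Z$ (see [ADH13]).

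Whether $\mathbb T_{\log}$ has a good model theory was raised in [ADH13]. Gehret's thesis [G3] conjectures model completeness and describes a strategy towards it. It is known that $\mathbb T_{\log}$ is ω-free and newtonian [ADH]. To my knowledge, the tameness theorems proved so far concern only its asymptotic couple $(\Gamma_{\log},\psi)$. They give quantifier elimination [G1], NIP [G2], distality [GK] and a dimension theory [GKP]. Here we treat the field itself.

**Main Theorem.**

1. *The theory of $\mathbb T_{\log}$ is model complete.*
2. *It is axiomatized by (L1)–(L3) of §2 together with (L4) of §6, and it is decidable.*
3. *Every subset of $\mathbb R^m$ definable with parameters in $\mathbb T_{\log}$ is semialgebraic. Every definable subset of $\mathbb R^m\times\Gamma_{\log}^n$ is definable in the two-sorted structure formed by the real field, $(\Gamma_{\log},\psi)$ and scalar multiplication.*
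4. *$\mathbb T_{\log}$ is distal, and hence NIP.*

**Method.** The difficulty is that not every element is a logarithmic derivative. When a model is extended, one must control how well the new elements are approximated by logarithmic derivatives. We introduce a property called *freeness*: the missing limits of logarithmic derivatives satisfy no approximate linear differential relations. A lemma on valued fields (§3) turns this linear property into algebraic independence. Algebraic independence is what lets freeness survive differentially algebraic extensions, including newtonization. We verify the resulting axiom in $\mathbb T_{\log}$ using quasisymmetric series.

Adjoining copies of $\mathbb Z$ to $\Psi$, and studying best approximations by logarithmic derivatives, are ideas of Gehret [G1, G3]. Lemma 3.1 is a several-variable relative of an argument of Kaplansky [K]. The closing-off argument in §8 adapts one used for NTP₂ and NIP in [CH, JS].

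## 2. Log-fields

### Notation and quoted results

We follow [ADH]. An *H-field* is an ordered differential field $K$ with constant field $C$ such that $f>C$ implies $f'>0$, and the convex hull $\mathcal O$ of $C$ equals $C+\mathfrak o$, where $\mathfrak o$ is the maximal ideal of $\mathcal O$. Let $v:K^\times\to\Gamma$ be the valuation. Then $f\preceq g$, $f\prec g$, $f\asymp g$, $f\sim g$ mean $vf\ge vg$, $vf>vg$, $vf=vg$, $f-g\prec g$. A differential subfield with residue field equal to its constant field is again an H-field.

Subscripts indicate the field when needed. Embeddings preserve the whole language, "d-algebraic" means differentially algebraic, and $E\le_\exists K$ means that $E$ is existentially closed in $K$.

Put $f^\dagger=f'/f$ and $K^\dagger=\{f^\dagger:f\in K^\times\}$. For $vf\neq0$ put $\psi(vf)=v(f^\dagger)$, and let $\psi(0)=\infty$. Set $\Psi=\psi(\Gamma\setminus\{0\})$ and $I(K)=\{f:vf>\Psi\}$. We use the following basic properties freely.

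- The map $\psi$ is a valuation on $\Gamma$. If $\psi(\alpha)<\psi(\beta)$, then $\beta=o(\alpha)$, that is, $n|\beta|<|\alpha|$ for all $n$.
- For $f\ne0$ we have $f\asymp1$ iff $f^\dagger\in I(K)$.
- If $0\ne f\not\asymp1$, then $f\succ1$ iff $f^\dagger>0$, and $g\preceq f$ implies $g'\preceq f'$.

If $K$ has asymptotic integration, then $I(L)\cap K=I(K)$ for each H-field $L\supseteq K$, and $s(\beta+\psi(\beta))=\psi(\beta)$ defines a map $s:\Gamma\to\Psi$. It satisfies the successor identity [G1, Lemma 3.4]:
$$s\alpha<s\beta\ \Longrightarrow\ \psi(\alpha-\beta)=s\alpha.\tag{2.1}$$

**Fact 2.1.** All references are to [ADH].

1. An ω-free H-field has asymptotic integration. It has no element $a$ with $a+g^\dagger\prec g$ for all $g$ with $vg\in\Psi$ (11.6.1, 11.6.8, 11.7.3).
2. An H-field $G$ is ω-free in each of these cases:
   - $G$ is d-algebraic over an ω-free H-subfield (13.6.1);
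   - $\Psi_G$ has no maximum, and $G$ is a union of H-subfields whose $\Psi$-sets have a maximum (11.7.15);
   - $G\subseteq K$, where $K$ is an ω-free H-field and $\Psi_G$ is cofinal in $\Psi_K$ (11.7.20).
3. An ω-free H-field with divisible value group has a *newtonization*. This is an immediate d-algebraic newtonian extension that embeds over it into every newtonian H-field extension (14.5.4).
4. An ω-free newtonian H-field $K$ is henselian, and satisfies $\partial K=K$ and $I(K)=\partial\mathfrak o=(1+\mathfrak o)^\dagger$ (Chapter 14, especially 14.2.2 and 14.2.5).
5. Let $K$ be an ω-free newtonian H-field with divisible value group. Take a pseudocauchy sequence in $K$ with no pseudolimit in $K$, and pseudolimits $a,a^*$ in H-field extensions with asymptotic integration. Then $K\langle a\rangle$ is immediate over $K$, and $a\mapsto a^*$ gives an isomorphism $K\langle a\rangle\to K\langle a^*\rangle$ over $K$ (14.0.2, 11.4.7, 11.4.8).
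6. The union of a chain of ω-free newtonian H-fields is ω-free and newtonian. Indeed, ω-freeness is a $\forall\exists$ condition, and Newton degrees are preserved along the chain (13.6.13).
7. $\mathbb T_{\log}$ is ω-free and newtonian (11.7.15, 15.0.1).
8. The theory of $\mathbb T$ is model complete. Every ω-free H-field $K$ with small derivation has an extension $K^{\rm nl}\equiv\mathbb T$ that embeds over $K$ into every extension elementarily equivalent to $\mathbb T$ (§14.5 and Chapter 16).

### The basic axioms

A **log-field** is an H-field $K$ satisfying the following axioms.

- **(L1)** $K$ is real closed, ω-free and newtonian.
- **(L2)** $K^\dagger$ is a $C$-linear subspace of $K$.
- **(L3)** $s0=\min\Psi$ and $s0>0$. For $\rho\in\Psi$, the element $s\rho$ is the immediate successor of $\rho$ in $\Psi$. Every element of $\Psi$ other than $s0$ is such a successor.

The field $\mathbb T_{\log}$ is a log-field, with $\Psi=\{v\gamma_0<v\gamma_1<\cdots\}$, where $\gamma_n=\ell_n^\dagger=1/(\ell_0\cdots\ell_n)$. Unions of chains of log-fields are log-fields.

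In a log-field, $vf\mapsto f^\dagger$ identifies $\Gamma$ with the $C$-vector space $K^\dagger/I(K)$. We write $\mathbf\Gamma(K)$ for the two-sorted structure consisting of the ordered field $C$, the asymptotic couple $(\Gamma,\psi)$, and this scalar multiplication.

If $E\subseteq K$ are log-fields, then $\Psi_E=\Psi_K\cap\Gamma_E$, and this set is closed under successors and predecessors. So $\Psi_K\setminus\Psi_E$ is a union of convex subsets $\{s^n\tau:n\in\mathbb Z\}$ of $\Psi_K$.

**Lemma 2.2 (hulls).** *Let $K$ be a log-field and $G\subseteq K$ an ω-free H-subfield with $C_G$ real closed. Let $V$ be a $C_G$-subspace of $G\cap K^\dagger$ such that $G^\dagger\subseteq V+I(G)$ and $v(V)\cap\Psi_K$ is closed under predecessors.*

*Then there is a log-field $F$ with $G\subseteq F\subseteq K$ that is d-algebraic over $G$ and satisfies $C_F=C_G$ and $F^\dagger=V+I(F)$. Every embedding $j$ of $G$ into a log-field $L$ with $j(V)\subseteq L^\dagger$ extends to $F$.*

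We call $F$ a *hull* of $(G,V)$.

*Proof.* The group $\Gamma_V=\{vf:f\in K^\times,\ f^\dagger\in V\}$ is divisible and contains $\Gamma_G$. Choose $f_i>0$ with $f_i^\dagger\in V$ whose values form a $\mathbb Q$-basis of $\Gamma_V$ over $\mathbb Q\Gamma_G$. The differential field $G_1=G((f_i)_i)$ has residue field $C_G$. Its real closure is an ω-free H-field with constants $C_G$ and value group $\Gamma_V$. Let $F\subseteq K$ be a newtonization of this real closure.

Then $F$ satisfies (L1). Since $\Gamma_F=\Gamma_V$ and $I(F)\subseteq F^\dagger$, we get $F^\dagger=V+I(F)$ and $\Psi_F=v(V)\cap\Psi_K$. This gives (L2) and (L3).

Given $j$, choose $g_i>0$ in $L$ with $g_i^\dagger=j(f_i^\dagger)$. Consider $h=e\prod f_i^{k_i}$, where $e\in G^\times$ and the $k_i\in\mathbb Z$ are not all zero. Put $h^*=j(e)\prod g_i^{k_i}$. Then $h^\dagger\in G\setminus I(G)$, so $(h^*)^\dagger=j(h^\dagger)\notin I(L)$ and $h^*\not\asymp1$. Moreover,
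$$h^*\succ1\iff h^\dagger>0\iff h\succ1.$$
Hence $f_i\mapsto g_i$ preserves dominant terms of polynomials and extends $j$ to $G_1$. Extend it to the real closure, and then to $F$ by Fact 2.1(3). ∎

**Lemma 2.3.** *Suppose the log-field $K$ is an immediate extension of an H-subfield $G$. Then every embedding of $G$ into a $|K|^+$-saturated log-field extends to $K$.*

*Proof.* All intermediate differential fields are ω-free H-fields, by Fact 2.1(2). The domain of a maximal extension of the embedding is newtonian, by Fact 2.1(3). An element of $K$ outside this domain would be a pseudolimit of a pseudocauchy sequence with no pseudolimit in the domain. Saturation and Fact 2.1(5) would then extend the embedding further. ∎

### Adding a copy of $\mathbb Z$ on top of $\Psi$

Let $E\subseteq K$ be log-fields and $C=C_E$. A *top chain over $E$* is a family $(x_n)_{n\in\mathbb Z}$ in $K$ with
$$x_n>C_K,\qquad x_{n+1}'=x_n^\dagger,\qquad \tau_n:=v(x_n^\dagger)>\Psi_E.$$
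Then $vx_{n+1}=\tau_n-\tau_{n+1}$ and $s\tau_n=\tau_{n+1}$. We put
$$\gamma=x_0^\dagger,\qquad\lambda=-\gamma^\dagger.$$

If $K$ is $\aleph_1$-saturated, every $\tau\in\Psi_K$ above $\Psi_E$ occurs as $\tau_0$. Indeed, for any $N$ we can choose $x_{-N}>C_K$ with $\psi(vx_{-N})=s^{-N}\tau$ and integrate successively. Saturation then gives a full chain.

**Lemma 2.4.** *Given a top chain, there is a log-field $E^+\subseteq K$ containing $E$ and the $x_n$, d-algebraic over $E\langle\gamma\rangle$, with constants $C$ and*
$$\Gamma_{E^+}=\Gamma_E+\sum_nC\tau_n,\qquad \Psi_{E^+}=\Psi_E\cup\{\tau_n:n\in\mathbb Z\},$$
$$(E^+)^\dagger=E^\dagger+C\lambda+\sum_nCx_n^\dagger+I(E^+).$$
*Every top chain over $E$ in a log-field $L$ is the image of $(x_n)$ under an embedding $E^+\to L$ over $E$.*

*Moreover, a quantifier-free formula $\theta(Y)$ over $E$ holds of $\gamma$ iff it holds of all $\phi\in E^{>0}$ with $v\phi\in\Psi_E$ sufficiently large.*

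*Proof.* By (2.1),
$$\psi(\alpha-\tau_0)=s\alpha\quad(\alpha\in\Gamma_E),\qquad\text{so}\qquad v(\lambda+g^\dagger)=s(vg)\quad(g\in E^\times).\tag{2.2}$$
Thus $\lambda$ is a pseudolimit of elements $-g^\dagger$ with $vg$ cofinal in $\Psi_E$. By Fact 2.1(1) and (5), $E\langle\lambda\rangle$ is immediate over $E$, and its isomorphism type over $E$ is determined.

Nonzero elements of $\Gamma_E+C\tau_0$ have $\psi$-values in $\Psi_E$, whereas $\psi(vx_n)=\tau_n$. So $\tau_0$ and the $vx_n$ are linearly independent over $\Gamma_E$. The ordering of the group they generate over $\Gamma_E$ is also determined: $vx_n<0$, and $\alpha\in\Gamma_E$ exceeds $\tau_0$ iff $\alpha>\Psi_E$. Hence
$$G=E\langle\lambda\rangle(\gamma,\ x_n:n\in\mathbb Z)$$
is an H-field with constants $C$, determined up to isomorphism over $E$.

For $N\ge0$, the H-subfield obtained by restricting to $n\le N$ has $\max\Psi=\tau_N$. So $G$ is ω-free. Let $E^+$ be a hull of $(G,\ E^\dagger+C\lambda+\sum Cx_n^\dagger)$.

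The determination of $E\langle\gamma\rangle$ used only that $\gamma>0$ and $\Psi_E<v\gamma\in\Psi_K$. The last assertion therefore follows by compactness. ∎

## 3. From linear to algebraic independence

In this section $G\subseteq M$ are valued fields of residue characteristic zero, and $\Gamma=\Gamma_G$. Let $\Delta\neq\Gamma$ be a convex subgroup with $\Gamma/\Delta$ densely ordered. For each $\alpha<\Delta$ there is then $\eta<\Delta$ with $2\eta\ge\alpha$. Hence
$$R_\Delta=\{h\in M:vh>\Gamma^{<\Delta}\}$$
is a valuation ring of $M$. Call a family $(u_i)$ in $M$ *$\Delta$-free over $G$* if:

- for each $i$ and each $\alpha\in\Gamma^{<\Delta}$ there is $z\in G$ with $v(u_i-z)>\alpha$; and
- no finite sum $\sum a_iu_i$ with $a_i\in G$ and $\min va_i=0$ lies in $G+R_\Delta$.

Changing the $u_i$ by elements of $R_\Delta$ preserves this property.

**Lemma 3.1.** *Let $\Delta_1,\dots,\Delta_r$ be distinct subgroups of this kind, and take a $\Delta_j$-free family for each $j$. The combined family is algebraically independent over $G$ and generates an immediate extension of $G$.*

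*Proof.* We may assume the combined family is finite, say $u=(u_1,\dots,u_m)$. Let $\Delta(i)$ be the subgroup attached to $u_i$. A *radius* is a tuple $\alpha\in\Gamma^m$ with $\alpha_i<\Delta(i)$ for all $i$. For $P\in G[X_1,\dots,X_m]$, write $P(X+Y)=\sum_\nu P_\nu(X)Y^\nu$.

We show by induction on degree that for each $P\ne0$ there is a radius $\alpha$ with
$$vP_\nu(u)+\nu\cdot\alpha>vP(u)\qquad\text{for all }\nu\ne0.\tag{3.1}$$
This proves the lemma. It gives $P(u)\ne0$, and $P(z)\sim P(u)$ whenever $z\in G^m$ and $v(z_i-u_i)>\alpha_i$ for all $i$.

Let $P$ be nonconstant, and discard the variables that do not occur in it. By induction, some radius $\alpha^0$ satisfies (3.1) for all the partial derivatives $P_{e_i}$. So $\beta_i:=vP_{e_i}(u)$ lies in $\Gamma$. Since nonzero integers have value $0$,
$$vP_\nu(u)+(\nu-e_i)\cdot\alpha^0\ge\beta_i\qquad\text{whenever }\nu_i>0.\tag{3.2}$$
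The sets $S_i=\beta_i+\Gamma^{<\Delta(i)}$ are initial segments of $\Gamma$ without maximum. Let $S$ be the smallest of them.

If $vP(u)$ is at most some element of $S$, choose a radius $\alpha\ge\alpha^0$ with $\beta_i+\alpha_i>vP(u)$ for all $i$. Then (3.2) gives (3.1).

It remains to refute $vP(u)>S$. Assume this, and let $Q=\{i:S_i=S\}$. The stabilizer of $S_i$ under translation is $\Delta(i)$, so all $i\in Q$ have the same $\Delta(i)=\Delta$. Scale $P$ so that $\min_{i\in Q}\beta_i=0$. Then $S=\Gamma^{<\Delta}$ and $P(u)\in R_\Delta$.

Choose $\eta<\Delta$ with $2\eta\ge\alpha_i^0$ for all $i\in Q$. Choose a radius $\alpha\ge\alpha^0$ with $\alpha_i=\eta$ for $i\in Q$, and $\beta_i+\alpha_i>S$ for $i\notin Q$. Take $z\in G^m$ such that $h=z-u$ satisfies $vh_i>\alpha_i$ for all $i$.

If $\nu_i>0$ for some $i\notin Q$, then $P_\nu(u)h^\nu\in R_\Delta$ by (3.2). The same holds if $\nu$ is supported in $Q$ and $|\nu|\ge2$, because then, for $\nu_i>0$,
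$$|\nu|\eta\ \ge\ (|\nu|-1)\,2\eta\ \ge\ (\nu-e_i)\cdot\alpha^0.$$
Also, $(P_{e_i}(z)-P_{e_i}(u))h_i$ is an integer combination of terms $P_\nu(u)h^\nu$ with $|\nu|\ge2$. Taylor's formula therefore gives
$$P(z)-\sum_{i\in Q}P_{e_i}(z)(z_i-u_i)\in R_\Delta.$$
Since $vP_{e_i}(z)=\beta_i$, this contradicts $\Delta$-freeness. ∎

## 4. Free log-fields

Let $F$ be a log-field, with constants $C$ and value group $\Gamma$. A **cut** of $F$ is a nonempty proper initial segment $D$ of $\Psi$ without maximum.

Fix a cut $D$ and an element $\phi\in F^{>0}$ with $\sigma=v\phi\in\Psi\setminus D$. Let $M$ range over H-field extensions of $F$. Put
$$\Delta=\{\alpha\in\Gamma:\psi(\alpha)>D\},\qquad J=\{h\in M:vh>D\},\qquad R=\phi^{-1}J,\qquad\nabla h=(h/\phi)'.$$
For $\rho\in D$ we have $\psi(\rho-\sigma)=s\rho$. Hence $D-\sigma$ is cofinal in $\Gamma^{<\Delta}$, and $R=R_\Delta$. Distinct cuts give distinct groups $\Delta$. For $h\in F$,
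$$h\in J\iff vh>\rho\text{ for some }\rho\in\Psi\setminus D.\tag{4.1}$$
Indeed, if $vh\ge\sigma+\beta$ with $\beta\in\Delta$, take $\rho\in\Psi\setminus D$ with $s\rho<\min(\sigma,\psi(\beta))$.

### Operators

Let $h\in F$ and $vh=\rho\in D$. Induction on $k$ gives $\psi(v(\nabla^kh/\phi))=s\rho$ and
$$v(\nabla^kh)=\rho+k(s\rho-\sigma).$$
Put $\rho^*=(\rho+s\rho)/2$. Since $s\rho-\sigma$ and $s^2\rho-\sigma$ are $o(s\rho-\rho)$, we obtain, for $\rho\in D$,
$$h\in M,\quad vh\ge s\rho,\quad a\in R\quad\Longrightarrow\quad v(a\nabla^kh)>\rho^*.\tag{4.2}$$
In particular $\nabla J\subseteq J$. We have $\nabla\circ a=a\nabla+a'/\phi$, and $a'/\phi\in R$ whenever $a\in R$.

In the rest of this section, $G$ is a differential subfield of $F$ containing $C$ and $\phi$. An *operator over $G$* is a sum $\sum a_k\nabla^k$ with $a_k\in R\cap G$. It is *negligible* if $va_k>\Delta$ for all $k$.

Let $B=(B_1,\dots,B_m)$ be a tuple of operators, where $B_j$ has order $k_j$ and a leading coefficient of value $\beta_j$. Call $B$ **separated** (at $D$) if all $\beta_j\in\Delta$ and the pairs $(k_j,\beta_j)$ are distinct. We write $Bu=\sum_jB_ju_j$.

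No nontrivial $C$-linear combination of a separated tuple is negligible. Since the residue field is $C$, Gaussian elimination shows that every finite-dimensional $C$-space of operators over $G$ has, modulo negligible operators, a basis represented by a separated tuple over $G$.

For separated $B$ and $u\in(F^\dagger)^m$,
$$\min_jvu_j=\rho\in D\quad\Longrightarrow\quad v(Bu)=\min_jv(B_ju_j)<\rho^*.\tag{4.3}$$
To see this, note that each $u_j$ either lies in $J$ or has value $\rho_j\in D$. In the second case,
$$v(B_ju_j)=\rho_j+k_j(s\rho_j-\sigma)+\beta_j<\rho_j^*.$$
These values are distinct: by (4.2) when the $\rho_j$ differ, and by separatedness when they agree.

### Limits

Call $y\in M$ a **limit** (at $D$) if for every $\rho\in D$ there is $u\in F^\dagger$ with $v(y-u)>\rho$. It is a *limit from $G$* if $u$ can always be taken in $F^\dagger\cap G$. It is *trivial* if $y\in F^\dagger+J$.

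A finite tuple $y$ of limits is *independent* if no $C$-linear combination with coefficients not all zero is trivial. It is *free over $G$* if, for operators $A_i$ over $G$,
$$\sum_iA_iy_i\in G+J\quad\Longrightarrow\quad\text{all }A_i\text{ are negligible}.$$

**Definition.** $F$ is **free at $D$** if, in every $M$, every independent tuple of limits at $D$ is free over $F$. It is **free** if it is free at every cut.

This does not depend on $\phi$. Changing $\phi$ composes $\nabla$ with a unit of $R\cap F$, which preserves both the ring of operators and its negligible elements.

**Lemma 4.1.** *Let $y$ be an independent tuple of limits from $G$ that is not free over $G$. Then there are a separated $B$ over $G$, of length $m\ge1$, and nontrivial limits $z_1,\dots,z_m\in\sum_iCy_i$ such that $Bz\in G+J$.*

*Proof.* If $A$ is a negligible operator over $G$, then $A(y_i-u)\in J$ for every good enough approximation $u$ to $y_i$, by (4.2). So $Ay_i\in G+J$.

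Take a relation $\sum A_iy_i\in G+J$ with the $A_i$ not all negligible. Modulo negligible operators, write $A_i\equiv\sum_jc_{ij}B_j$, where $B$ is a separated basis of the span of the $A_i$. Put $z_j=\sum_ic_{ij}y_i$. For each $j$ some $c_{ij}$ is nonzero, so $z_j$ is nontrivial. ∎

Given a separated $B$, call $b\in F$ *approximable* if for every $\rho\in D$ there is $u\in(F^\dagger)^m$ with $v(Bu-b)>\rho$. Call $b$ *attained* if $Bu-b\in J$ for some $u\in(F^\dagger)^m$.

**Lemma 4.2.** *The element $b$ is approximable iff $Bz-b\in J$ for some tuple $z$ of limits in some $M$. For any such $z$, the element $b$ is attained iff all $z_j$ are trivial.*

*Proof.* Both "if" directions follow from (4.2).

Suppose $b$ is approximable. Choose $u^\rho$ with $v(Bu^\rho-b)>s\rho$. By (4.3), $v(u^\rho_j-u^{\rho'}_j)>\rho$ for $\rho<\rho'$ in $D$. An elementary extension of $F$ then contains $z$ with $v(z_j-u_j^\rho)>\rho$ for all $j$ and $\rho$. By (4.2), $Bz-b\in J$.

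Now suppose $Bz-b\in J$ and $Bu-b\in J$, with $u\in(F^\dagger)^m$. Given $\rho\in D$, choose $w\in(F^\dagger)^m$ with $v(z_j-w_j)\ge s\rho$. Then $v(B(w-u))>\rho^*$, so $v(w_j-u_j)>\rho$ by (4.3). Hence $z_j-u_j\in J$. ∎

A *jet* of $y$ is any family $(y_{ik})_{i,\,k\ge0}$ in $M$ with $y_{ik}-\nabla^ky_i\in J$.

Suppose $y$ is a nonempty tuple of limits from $G$ that is free over $G$. Differences of approximations to $y_1$ show that $D\cap\Gamma_G$ is cofinal in $D$. So §3 applies to $\Delta\cap\Gamma_G$, with the same ring $R$. Every jet of $y$, divided by $\phi$, is then $(\Delta\cap\Gamma_G)$-free over $G$. Thus Lemma 3.1 applies to jets.

**Lemma 4.3.** *Suppose $F$ is d-algebraic over $G$, and let $y$ be a tuple of limits. If every jet of $y$ is algebraically independent over $G$, then $y$ is free over $F$. In particular, a tuple of limits from $G$ that is free over $G$ is free over $F$.*

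*Proof.* Suppose $\sum A_iy_i-b\in J$, where $b\in F$ and the $A_i$ are operators over $F$, not all negligible. Absorb negligible terms into $b$, as in Lemma 4.1. We may then assume that $A_1$ has order $r$ and leading coefficient in $R^\times$. For each $j\ge0$,
$$\sum_i(\nabla^j\circ A_i)y_i-\nabla^jb\in J,$$
and $\nabla^j\circ A_1$ has order $r+j$ and the same leading coefficient as $A_1$.

Put $y_{ik}=\nabla^ky_i$ when $i\ne1$ or $k<r$, and call this subfamily $Y$. Recursively choose $y_{1,r+j}$ so that the $j$-th displayed expression becomes exactly zero when each $\nabla^ky_i$ is replaced by $y_{ik}$. By induction, $y_{1,r+j}-\nabla^{r+j}y_1\in J$. So we have constructed a jet.

Let $G_1$ be the differential field generated over $G$ by $b$ and the coefficients of the $A_i$. It has finite transcendence degree over $G$. All the $y_{1,r+j}$ lie in $G_1(Y)$, so they are algebraically dependent over $G(Y)$. This contradicts the hypothesis. The last assertion follows from Lemma 3.1. ∎

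**Proposition 4.4.** *Suppose $F$ is d-algebraic over $G$ and $F^\dagger\subseteq(F^\dagger\cap G)+J$. Then $F$ is free at $D$ iff, for every separated $B$ over $G$, every approximable $b\in G$ is attained.*

*Proof.* Suppose $F$ is free at $D$ and $b$ is approximable. Take $z$ as in Lemma 4.2. Modulo trivial limits, write $z_j\equiv\sum_lc_{jl}y_l$, where $y$ is a basis of the span of the $z_j$. Then
$$\sum_l\Big(\sum_jc_{jl}B_j\Big)y_l\in F+J,$$
and none of these operators is negligible. So $y$ is empty, and $b$ is attained.

Conversely, assume the stated condition. All limits are limits from $G$. By Lemmas 4.1 and 4.2, every independent tuple is free over $G$. By Lemma 4.3 it is free over $F$. ∎

We record one more computation. Suppose $\rho_n=s^n\rho_0$ $(n\ge0)$ is cofinal in $D$, and $w_n\in F^\dagger$ has value $\rho_n$. Let $z$ be an $m$-tuple of limits with $vz_j\ge\rho_0$. Subtracting leading terms successively gives $c_n\in C^m$ such that every entry of $z-\sum_{i<n}c_iw_i$ has value at least $\rho_n$. We call $(c_n)$ the *expansion* of $z$.

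If $B$ is separated and $Bz-b\in J$, put $r_n=b-B(\sum_{i<n}c_iw_i)$. By (4.2) and (4.3),
$$r_n=B(c_nw_n)+r_{n+1},\qquad r_{n+1}\prec B_jw_n\quad\text{for all }j.\tag{4.4}$$

## 5. Extensions that preserve freeness

Suppose $F\subseteq\tilde F$ are log-fields with the same constants and the same $\Psi$, and $\alpha=vf\in\Gamma_{\tilde F}\setminus\Gamma_F$. Then
$$D_\alpha:=\psi(\alpha-\Gamma_F)=v(f^\dagger-F^\dagger)$$
is an initial segment of $\Psi_F$. It has no maximum, because each element of $\tilde F$ with value in $\Psi_F$ is asymptotic to an element of $F^\dagger$.

**Proposition 5.1.** *Let $F\subseteq\tilde F$ be log-fields with constant fields $C\subseteq\tilde C$. Suppose $F$ is free and $\Psi_F$ is cofinal in $\Psi_{\tilde F}$. Let $d$ be the differential transcendence degree of $\tilde F$ over $F$. Then $\tilde F$ is free in each of the following cases.*

*(a) $d=0$ and $\Gamma_{\tilde F}$ is the $\tilde C$-span of $\Gamma_F$.*

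*(b) $d\le1$, $\tilde C=C$, and $\Gamma_{\tilde F}=\Gamma_F+\sum_{n\in\mathbb Z}Cs^n\tau$ for some $\tau\in\Psi_{\tilde F}\setminus\Psi_F$.*

*(c) $d\le1$, $\tilde C=C$, $\Psi_{\tilde F}=\Psi_F$, and $\Gamma_{\tilde F}=\Gamma_F+C\alpha$, where $\alpha\notin\Gamma_F$ and $D_\alpha\ne\Psi_F$.*

*Proof.* Let $D$ be a cut of $\tilde F$ and $y$ an independent tuple of limits at $D$. Choose $\phi\in F$ with $\sigma=v\phi$ above $D$, and also above $\tau$ in case (b) and above $D_\alpha$ in case (c). We may subtract elements of $\tilde F^\dagger$ from the $y_i$.

**Case (a).** Let $(e_l)$ be a $C$-basis of $\tilde C$. Taking residues shows that
$$v\Big(\sum_le_lf_l\Big)=\min_lvf_l\qquad(f_l\in F).\tag{5.1}$$
Thus $G=F(\tilde C)$ has value group $\Gamma_F$. Let $V$ be the $\tilde C$-span of $F^\dagger$. Then $\tilde F^\dagger=V+I(\tilde F)$, and so $\Psi_{\tilde F}=\Psi_F$. By Lemma 4.3 it suffices to show that $y$ is free over $G$.

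Suppose $\sum A_iy_i-b\in J$ over $G$, with the $A_i$ not all negligible. Multiplying by a common denominator of value $0$, we may assume that $b$ and all coefficients lie in $F[\tilde C]$. By (5.1), each $A_i$ is a $\tilde C$-linear combination of operators over $F$. Hence there is a separated $B$ over $F$ with $A_i\equiv\sum_jc_{ij}B_j$ modulo negligible operators, where the $c_{ij}\in\tilde C$ are not all zero.

Put $z_j=\sum_ic_{ij}y_i$. Absorbing the negligible terms by means of approximations from $V$, we get $Bz-\tilde b\in J$ for some $\tilde b=\sum e_lb_l\in F[\tilde C]$. Expand the approximations to $z$ in the basis $(e_l)$. Then (5.1) shows that each $b_l$ is approximable in $F$, and hence attained by Proposition 4.4. So $\tilde b$ is attained in $\tilde F$. By Lemma 4.2 all $z_j$ are trivial, contradicting the independence of $y$.

**Case (b).** Put $\tau_n=s^n\tau$. Choose $t_{-1}\in\tilde F$ of value $\tau_{-1}-\sigma$, and define $t_{n+1}=t_n^\dagger/\phi$. By (2.1),
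$$vt_n=\tau_n-\sigma,\qquad\psi(vt_n)=\tau_{n+1}\notin\Psi_F.$$
So the $vt_n$ are linearly independent over $\Gamma_F$. Consequently $\tilde F$ is d-algebraic over the differential field $G=F(t_{-1},t_0,t_1,\dots)$.

For $n\ge0$ put $w_n=\phi t_n=t_{n-1}^\dagger$. For $n<0$ let $w_n$ be the logarithmic derivative of an element of value $\tau_{n-1}-\sigma$. Then $vw_n=\tau_n$, and
$$\tilde F^\dagger=F^\dagger+\sum_{n\in\mathbb Z}Cw_n+I(\tilde F),\qquad\Psi_{\tilde F}=\Psi_F\cup\{\tau_n:n\in\mathbb Z\}.$$

*First suppose $D\cap\Psi_F$ is cofinal in $D$.* Either all $w_n$ lie in $J$, or some $\rho\in D$ exceeds all $\tau_n$. In the second case arrange $vy_i>\rho$, and note that elements of $\tilde F^\dagger$ of value greater than $\rho$ lie in $F^\dagger+I(\tilde F)$. In either case, $y$ is an independent tuple of limits for $F$ at its cut $D\cap\Psi_F$.

Since $F$ is free, Lemma 3.1 shows that every jet $Y$ of $y$ is algebraically independent over $F$, and that $F(Y)$ has value group $\Gamma_F$. Thus the $t_n$ are algebraically independent over $F(Y)$. So $Y$ is algebraically independent over $G$, and Lemma 4.3 applies.

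*Otherwise, $(\tau_n)$ is cofinal in $D$.* Arrange $vy_i\ge\tau_0$, so that the $y_i$ are limits from $G$. By Lemma 4.3 it suffices to show that $y$ is free over $G$. If it is not, take $B,z$ as in Lemma 4.1 and $b\in G$ with $Bz-b\in J$. Let $(c_n)$ and $(r_n)$ be as in (4.4).

Choose $N\ge0$ such that $b$ and the coefficients of $B$ lie in $G_N=F(t_{-1},\dots,t_{N-1})$, and put $k=\max k_j$. Since $t_i'/\phi=t_it_{i+1}$,
$$\nabla^lw_i\in\phi\, t_i\,\mathbb Z[t_{i+1},\dots,t_{i+l}].$$
Let $n\ge N+k$. Then $r_n$ is a polynomial in $t_N,t_{N+1},\dots$ over $G_N$, and each of its nonconstant monomials is divisible by some $t_i$ with $N\le i<n$. Distinct monomials have values in distinct cosets of $\Gamma_{G_N}$.

If $c_n\ne0$, then (4.3) and (4.4) give
$$vr_n\in\Gamma_{G_N}+v\big(t_nt_{n+1}^{k_j}\big)$$
for some $j$. This is impossible, since that monomial does not occur in $r_n$. So $c_n=0$ for all large $n$, and every $z_j$ is trivial. This is a contradiction.

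**Case (c).** Let $w=f^\dagger$, where $vf=\alpha$. For $F$, this is a nontrivial limit at $D_\alpha$. Since $F$ is free, Lemma 3.1 shows that $w$ is differentially transcendental over $F$. So $\tilde F$ is d-algebraic over $G=F\langle w\rangle$. Also $\tilde F^\dagger=F^\dagger+Cw+I(\tilde F)$.

If $D\subseteq D_\alpha$, then $w$ is a limit at $D$ for $F$, and hence so is each $y_i$. Otherwise take $\rho\in D\setminus D_\alpha$ and arrange $vy_i>\rho$. Elements of $\tilde F^\dagger$ of value greater than $\rho$ lie in $F^\dagger+I(\tilde F)$, so again each $y_i$ is a limit at $D$ for $F$.

The tuple $y$ is independent for $F$. If $D=D_\alpha$, so is $(w,y)$. Apply Lemma 3.1 over $F$, with one convex subgroup if $D=D_\alpha$ and two otherwise. It shows that any jet of $y$, together with $(\nabla^kw)_{k\ge0}$, is algebraically independent over $F$. So every jet of $y$ is algebraically independent over $G$, and Lemma 4.3 applies. ∎

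## 6. The axioms

Let $E$ be a log-field, and take $\gamma$, $\lambda$ and $E^+$ as in Lemma 2.4. The cuts of $E^+$ are the nonempty initial segments of $\Psi_E$ without maximum, including $\Psi_E$ itself. At all of them we can use $\phi=\gamma$, so that $\nabla h=(h/\gamma)'$. Our last axiom is the following.

> **(L4)** Let $B_1,\dots,B_m\in E\langle\gamma\rangle[\nabla]$ and $b\in E\langle\gamma\rangle$. Put $U=(E^\dagger+C\lambda)^m$ and
> $$S=\{\rho\in\Psi_E:\ v(Bu-b)>\rho\text{ for some }u\in U\}.$$
> If $S$ is nonempty and has no maximum, and $B$ is separated at $S$, then $v(Bu-b)>S$ for some $u\in U$.

This is a recursive scheme of first-order sentences about $E$. Indeed, fix $m$ and bounds on all orders and degrees. Then $B$, $b$ and $u$ are coded by finite tuples from $E$. After clearing denominators, each comparison of values is a quantifier-free statement about $\gamma$ and these tuples. The last part of Lemma 2.4 translates such a statement effectively into a formula about $E$. Finally, $a\in R$ means that $v(a\gamma)>\rho$ for all $\rho\in S$, so separatedness is also expressible.

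Let $T$ be the theory (L1)–(L4).

**Lemma 6.1.** *A log-field $E$ is a model of $T$ iff $E^+$ is free.*

*Proof.* At each cut $D$ we have $(E^+)^\dagger\subseteq E^\dagger+C\lambda+J$. So Proposition 4.4 applies with $G=E\langle\gamma\rangle$, and only $u\in U$ need be considered. If $b$ is approximable but not attained at $D$, then $S=D$ by (4.1). Thus (L4) says exactly that this never happens. ∎

**Lemma 6.2.** *Let $(F_i)$ be a chain of models of $T$ with $F_i\le_\exists F_j$ for $i<j$. Then $F=\bigcup F_i$ is a model of $T$.*

*Proof.* The union $F$ is a log-field, and $F_i\le_\exists F$ for all $i$. Take a top chain over $F$; it is also one over each $F_i$. Let $B,b,S$ satisfy the hypothesis of (L4) in $F$. Choose $i$ such that $B$ and $b$ are defined over $F_i\langle\gamma\rangle$, and let $S_i$ be the corresponding set computed in $F_i$.

By Lemma 2.4, membership in this definable set persists under extensions of log-fields. Since $F$ embeds over $F_i$ into an elementary extension of $F_i$, we get $S_i=S\cap\Psi_{F_i}$. This set contains $s0$ and is closed under $s$.

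For $h\in F_i\langle\gamma\rangle$ we have $vh>S$ iff $vh>S_i$. Indeed, put $\beta=v(h/\gamma)$. If $\beta\ge0$, both conditions hold. If $\beta<0$, they say $\psi(\beta)\notin S$ and $\psi(\beta)\notin S_i$ respectively, and $\psi(\beta)\in\Psi_{F_i}$ by (2.2).

It follows that $B$ is separated at $S_i$, and that the witness given by (L4) in $F_i$ also works in $F$. ∎

**Proposition 6.3.** *Every log-field $E\subseteq\mathbb T_{\log}$ containing all $\ell_n$ is a model of $T$. In particular $\mathbb T_{\log}\models T$.*

*Proof.* Take a top chain over $\mathbb T_{\log}$, and put $G=E\langle\gamma\rangle$. The only cut of $E^+$ is $D=\{v\gamma_n:n\ge0\}$.

Suppose $E^+$ is not free. Lemmas 4.3 and 4.1 give a separated $B$ over $G$, an element $b\in G$, and nontrivial limits $z_j$ with $Bz-b\in J$. By (2.2), $\Delta\cap\Gamma_G=\{0\}$. So the $B_j$ have distinct orders and leading coefficients of value $0$. Say $B_1$ has the largest order, $k$.

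Since $\Gamma_G=\Gamma_E+\mathbb Zv\gamma$, we can multiply by a common denominator of value $0$. So we may assume that $b$ and all coefficients of $B$ lie in $E[\lambda,\lambda',\dots][\gamma^{\pm1}]$.

Let $\mathfrak L=\bigcup_n\mathfrak L_n$. The Hahn field $\mathbb R[[\mathfrak L]]$, with termwise derivation, is an immediate H-field extension of $\mathbb T_{\log}$. We have
$$\gamma_n'=-\gamma_n(\gamma_0+\dots+\gamma_n).\tag{6.1}$$
So by Fact 2.1(5) we may identify $\lambda$ with $\sum_n\gamma_n$. We compute in $\mathbb R[[\mathfrak L]][\gamma^{\pm1}]$, where $\gamma'=-\lambda\gamma$.

Choose $N\ge1$ such that $b$ and all coefficients of $B$ lie in $H[\lambda,\lambda',\dots]$, where $H=\mathbb R[[\mathfrak L_{N-1}]][\gamma^{\pm1}]$. A real power series of bounded degree in $\gamma_N,\gamma_{N+1},\dots$ is an element of $\mathbb R[[\mathfrak L]]$. It is *quasisymmetric* if the coefficient of
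$$\gamma_{n_1}^{a_1}\cdots\gamma_{n_r}^{a_r}\qquad(N\le n_1<\dots<n_r,\ \ a_i\ge1)$$
depends only on $(a_1,\dots,a_r)$. Let $\mathcal S$ be the $H$-span of all these power series, and $\mathcal Q$ the $H$-span of the quasisymmetric ones.

Both are rings containing $\lambda$, and both are closed under the derivation. Indeed, by (6.1), differentiating a monomial multiplies it by an element of $H$ that depends only on its degree, plus a linear form in $\gamma_N,\gamma_{N+1},\dots$ whose coefficients depend only on the exponents and the relative order of the indices.

Put
$$\mu_n=\gamma^{-k}\gamma_n\gamma_{n+1}^k.$$
The monomials $\gamma_N,\gamma_{N+1},\dots$ are multiplicatively independent over $\mathfrak L_{N-1}\gamma^{\mathbb Z}$. This has two consequences:

- in an element of $\mathcal Q$, the coefficient of $\mu_n$ is the same for all $n\ge N$;
- $\mu_n$ does not occur in any element of $\gamma_i\mathcal S$ with $N\le i<n$.

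Expand $z$ using $w_n=\gamma_n$, and define $r_n$ as in (4.4). Then $r_N\in\mathcal Q$, and $r_n-r_N\in\sum_{N\le i<n}\gamma_i\mathcal S$. So the coefficient of $\mu_n$ in $r_n$ is independent of $n\ge N$.

On the other hand, $(\gamma_n/\gamma)^\dagger\sim\gamma_{n+1}$, and induction gives $\nabla^l\gamma_n\sim\gamma_n(\gamma_{n+1}/\gamma)^l$. Let $a\in C_E^\times$ be the residue of the leading coefficient of $B_1$. Then $B_1\gamma_n\sim a\mu_n$, and $B_j\gamma_n\prec\mu_n$ for $j\ne1$. By (4.4), the coefficient of $\mu_n$ in $r_n$ is $a\,c_{n,1}$.

Therefore $c_{n,1}$ is eventually equal to a constant $c$. Then $z_1\in E^\dagger+c\lambda+J$, so $z_1$ is trivial. This is a contradiction. ∎

## 7. Embeddings and model completeness

Let $F\models T$, and let $K$ and $L$ be $\aleph_1$-saturated log-fields extending $F$. We describe four ways of enlarging $F$ to a log-field $\tilde F\subseteq K$. All embeddings are over $F$.

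**Step A: constants.** Let $\tilde C$ be a real closed field between $C_F$ and $C_K$. By (5.1), each nonzero element of $F(\tilde C)$ is asymptotic to some $cf$ with $c\in\tilde C$ and $f\in F$. So $F(\tilde C)$ is an H-field, determined over $F$ by the ordered field $\tilde C$. It is d-algebraic over $F$, hence ω-free. Let $\tilde F$ be its hull with $V$ the $\tilde C$-span of $F^\dagger$. Then $\Psi_{\tilde F}=\Psi_F$.

*Every ordered field embedding $\tilde C\to C_L$ over $C_F$ extends to an embedding $\tilde F\to L$.*

**Step B1: a top copy of $\mathbb Z$.** Let $\tau\in\Psi_K$ with $\tau>\Psi_F$. Let $\tilde F=F^+$, formed from a top chain with $\tau_0=\tau$.

**Step B2: an inner copy of $\mathbb Z$.** Suppose $\Psi_F$ is cofinal in $\Psi_K$, and let $\tau\in\Psi_K\setminus\Psi_F$. Take $\phi\in F^{>0}$ with $\tau<\sigma=v\phi\in\Psi_F$. There are $t_n\in K^{>0}$, for $n\in\mathbb Z$, with
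$$vt_n=s^n\tau-\sigma,\qquad t_n^\dagger=\phi t_{n+1}.$$
Indeed, the recursion can be started at any index, and $K$ is $\aleph_1$-saturated.

The values $\psi(vt_n)=s^{n+1}\tau$ are distinct and lie outside $\Psi_F$. So $G=F(t_n:n\in\mathbb Z)$ is an H-field, determined over $F$ by $\phi$ and the position of $\tau$ relative to $\Psi_F$. It is ω-free by cofinality. Let $\tilde F$ be a hull of $(G,\ F^\dagger+\sum C_F\,\phi t_n)$.

*In Steps B1 and B2, every $\tau^*\in\Psi_L$ in the same position as $\tau$ relative to $\Psi_F$ is the image of $\tau$ under an embedding $\tilde F\to L$.*

**Step C: a new value.** Suppose $C_F=C_K$ and $\Psi_F=\Psi_K$. Let $\alpha=vf\in\Gamma_K\setminus\Gamma_F$, and put $w=f^\dagger$. Form $F^+\subseteq K^+$ from one top chain. By (2.2), for $u\in(F^+)^\dagger$ the value $v(w-u)$ lies in $\Psi_F$. Also $u$ is approximated by elements of $F^\dagger$ beyond any given element of $\Psi_F$. Hence
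$$v(w-(F^+)^\dagger)=v(w-F^\dagger)=D_\alpha.\tag{7.1}$$
Thus $w$ is a nontrivial limit for $F^+$ at the cut $D_\alpha$. Since $F^+$ is free, no $b\in F$ satisfies $v(w-b)>D_\alpha$.

So $w$ is a pseudolimit of a sequence in $F^\dagger$ with no pseudolimit in $F$. By Fact 2.1(5), $F\langle w\rangle$ is immediate over $F$. It is ω-free by cofinality. Let $\tilde F$ be a hull of $(F\langle w\rangle,\ F^\dagger+C_Fw)$.

*Every $\alpha^*\in\Gamma_L$ in the same position as $\alpha$ relative to the ordered set $\Gamma_F$ is the image of $\alpha$ under an embedding $\tilde F\to L$.*

To see this, take $\rho\in D_\alpha$. Choose $\beta,\varepsilon\in\Gamma_F$ with $\varepsilon>0$ and $\psi(\alpha-\beta)>\psi(\varepsilon)=s\rho$. Then $\alpha$ lies in $(\beta-\varepsilon,\beta+\varepsilon)$, so $\alpha^*$ does too, and $\psi(\alpha^*-\beta)>\rho$. Hence, if $vg=\alpha^*$, then $g^\dagger$ is a pseudolimit of the same sequence as $w$. Now apply Fact 2.1(5) and Lemma 2.2.

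**Lemma 7.1.** *In each step, $\tilde F\models T$ and $F\le_\exists\tilde F$.*

*Proof.* Take a new top chain over $\tilde F$, and use it to form $F^+\subseteq\tilde F^+$. Then $\Psi_{F^+}$ is cofinal in $\Psi_{\tilde F^+}$. By Lemmas 2.2 and 2.4, this extension falls under Proposition 5.1: case (a) for Step A, case (b) for Steps B1 and B2, and case (c) for Step C, using (7.1). So $\tilde F^+$ is free, and $\tilde F\models T$ by Lemma 6.1.

The embedding properties above show that $\tilde F$ embeds over $F$ into any sufficiently saturated elementary extension of $F$. Thus $F\le_\exists\tilde F$. ∎

**Theorem 7.2.** *Let $E\models T$, and let $K\supseteq E$ be an $\aleph_1$-saturated log-field. Then $E\le_\exists K$. If $L\supseteq E$ is a $|K|^+$-saturated log-field, then every embedding $\theta:\mathbf\Gamma(K)\to\mathbf\Gamma(L)$ over $\mathbf\Gamma(E)$ is induced by an embedding $K\to L$ over $E$.*

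*Proof.* Starting from $E$, build a chain of subfields $F$ of $K$, taking unions at limit stages:

1. apply Step A with $\tilde C=C_K$;
2. apply Step B1 until $\Psi_F$ is cofinal in $\Psi_K$;
3. apply Step B2 until $\Psi_F=\Psi_K$;
4. apply Step C until $\Gamma_F=\Gamma_K$.

By Lemmas 7.1 and 6.2 and induction, each field in the chain is a model of $T$ and is existentially closed in all later ones. The field $K$ is immediate over the last field $F$. So $F\le_\exists K$ by Lemma 2.3, and hence $E\le_\exists K$.

Given $\theta$, extend the inclusion $E\to L$ along the chain, using $\theta|_{C_K}$, $\theta(\tau)$ or $\theta(\alpha)$ at each step. The new value group is spanned by the old one together with the $s^n\tau$ or with $\alpha$. So the embedding continues to induce $\theta$. Finish with Lemma 2.3. ∎

**Proof of parts 1 and 2 of the Main Theorem.** Every log-field has an $\aleph_1$-saturated elementary extension. By Theorem 7.2, a model of $T$ is therefore existentially closed in every log-field extension. Robinson's test shows that $T$ is model complete.

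Let $C_0$ be the field of real algebraic numbers. The H-field $G=C_0(\ell_0,\ell_1,\dots)$ is ω-free by Fact 2.1(2). Let $P\subseteq\mathbb T_{\log}$ be a hull of $(G,\sum C_0\gamma_n)$. Then $P\models T$ by Proposition 6.3.

In any log-field $L$, choose $x_0,x_1,\dots$ with $x_0'=1$ and $x_{n+1}'=x_n^\dagger$. Since $s0>0$, all $x_n$ exceed $C_L$, and $\psi(vx_n)=s^{n+1}0$. So $\ell_n\mapsto x_n$ embeds $G$ into $L$, and this extends to $P$ by Lemma 2.2.

Thus $P$ embeds into every model of the model complete theory $T$, so $T$ is complete. By Proposition 6.3 it axiomatizes the theory of $\mathbb T_{\log}$. Being complete and recursively axiomatized, it is decidable. ∎

From now on $\mathbb M$ is a monster model of $T$.

**Corollary 7.3.** *Let $E$ be a small elementary submodel of $\mathbb M$.*

1. *The type over $E$ of a tuple of constants is determined by its ordered field type over $C_E$.*
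2. *The type over $E$ of an element of $\Psi_{\mathbb M}$ is determined by its position relative to $\Psi_E$.*
3. *The type over $E$ of a tuple from $\mathbf\Gamma(\mathbb M)$ is determined by its type over $\mathbf\Gamma(E)$ in the structure $\mathbf\Gamma(\mathbb M)$.*

*Proof.* Take a small $\aleph_1$-saturated model $K\subseteq\mathbb M$ containing $E$ and the given tuple. All embeddings between models are elementary. So (1) follows from Step A.

For (2), use Step B1 if the element exceeds $\Psi_E$. Otherwise, first enlarge $E$ by Steps B1 until its $\Psi$-set is cofinal in $\Psi_K$. This adds only elements above $\Psi_E$, so Step B2 then applies.

For (3), suppose two tuples have the same type over $\mathbf\Gamma(E)$ in $\mathbf\Gamma(\mathbb M)$. Saturation gives an embedding $\mathbf\Gamma(K)\to\mathbf\Gamma(\mathbb M)$ over $\mathbf\Gamma(E)$ taking the first to the second. Lift it by Theorem 7.2. ∎

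Part 3 of the Main Theorem follows from (1) and (3) by compactness, in every model of $T$. Likewise, every definable subset of $\Psi$ is a finite union of points and intervals of $\Psi$.

## 8. Distality

We use three results from [ACGZ]:

- distality can be tested with a single parameter (Proposition 1.10 and Corollary 1.11);
- it is preserved under bi-interpretation, and hence under adding imaginary sorts (Fact 1.14);
- $\mathbb T$ is distal (§7).

Tuples may be infinite but are small, and may have entries in $\mathbb M$ or in its value group. A *configuration over $b$* is an indiscernible sequence $(a_i)_{i\in\mathbb Q}$ such that $(a_i)_{i\ne0}$ is indiscernible over $b$. Call $b$ *harmless* if $a_0\equiv_ba_1$ for every configuration over $b$. Distality says that every $b$ is harmless.

If $b$ is harmless, every configuration over $b$ is indiscernible over $b$. To see this, apply harmlessness to the sequences $\big(a_i,(a_j)_{|j|\ge\varepsilon}\big)_{|i|<\varepsilon}$. Appending $b$ to every term then shows, by induction, that a tuple of harmless elements is harmless.

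Fix $b$ and a formula $\varphi$. Call a tuple $a$ *bad* if some configuration over $b$ satisfies $a_1=a$ and $\varphi(a_1,b)\wedge\neg\varphi(a_0,b)$. We will lengthen bad tuples while keeping $\varphi$ fixed. By compactness, the union of a chain of bad tuples is bad.

**Lemma 8.1.** *If $a$ is bad and $d$ is harmless, then $ad$ is bad.*

*Proof.* Let $(a_i)$ witness that $a$ is bad. By Ramsey's theorem and homogeneity, choose $d_i$ for $i\ne0$ such that $(a_id_i)_{i\ne0}$ is indiscernible over $b$ and $a_1d_1\equiv_bad$.

For rational $\varepsilon>0$, let $Z_\varepsilon=(a_jd_j)_{|j|\ge\varepsilon}$. The sequence $\big(a_i,(a_j)_{|j|\ge\varepsilon}\big)_{|i|<\varepsilon}$ is a configuration over the harmless tuple $(d_j)_{|j|\ge\varepsilon}$. So $a_0\equiv_{Z_\varepsilon}a_{\varepsilon/2}$, and some $d_0$ satisfies $a_0d_0\equiv_{Z_\varepsilon}a_{\varepsilon/2}d_{\varepsilon/2}$.

By compactness, one $d_0$ works for all $\varepsilon$. Then $(a_id_i)_{i\in\mathbb Q}$ is a configuration over $b$. Apply an automorphism over $b$ taking $a_1d_1$ to $ad$. ∎

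**Lemma 8.2.** *All elements of $C_{\mathbb M}$ and $\Gamma_{\mathbb M}$ are harmless.*

*Proof.* We begin with an observation. Let $b$ lie in a $\emptyset$-definable linear order. Suppose $\varphi(a,b)$ is implied by the position of $b$ relative to finitely many $a$-definable points. Then $a$ is not bad. Indeed, each such point $f(a)$ gives a monotone sequence $f(a_i)$. Since $b$ compares in the same way with $f(a_{-1})$ and $f(a_1)$, it compares in that way with $f(a_0)$.

By Corollary 7.3 and this observation, elements of $C_{\mathbb M}$ and $\Psi_{\mathbb M}$ are harmless.

Next let $b\in\Gamma_{\mathbb M}$, and suppose some tuple $a$ from $\mathbf\Gamma(\mathbb M)$ is bad. Take a small $\aleph_1$-saturated model containing $a$ and $b$, and append its constants and its $\Psi$-set to $a$, using Lemma 8.1. Repeat this along an increasing chain of length $\omega_1$. We obtain an $\aleph_1$-saturated model $N$ with $b\in\Gamma_N$, and a bad tuple $a$ from $\mathbf\Gamma(N)$ containing $C_N\cup\Psi_N$.

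Let $W$ be the $C_N$-span of the entries of $a$ in $\Gamma_N$. The value group of the model $P$ from §7 is spanned by its $\Psi$-set. Starting from a copy of $P$ in $N$, run the construction of Theorem 7.2, but use Step C only for $\alpha\in W$. This gives a model $E\subseteq N$ with
$$C_E=C_N,\qquad\Psi_E=\Psi_N,\qquad\Gamma_E=W.$$
By Step C and model completeness, the type of $b$ over $E$ is determined by its position relative to $W$. All elements of $W$ are $a$-definable. Compactness and the observation now show that $a$ is not bad, a contradiction.

Thus the structure induced on $\mathbf\Gamma(\mathbb M)$ is distal, and so is its expansion by imaginaries.

Finally, let $(a_i)$ be any configuration over $b\in\Gamma_{\mathbb M}$. By Corollary 7.3, the subset of $\Gamma_{\mathbb M}$ defined by $\varphi(a_i,\cdot)$ has a canonical parameter $e_i$ in $\mathbf\Gamma(\mathbb M)^{\rm eq}$. It is given by a fixed $\emptyset$-definable function of $a_i$. So $(e_i)$ is a configuration over $b$ in a distal structure. Hence $\varphi(a_0,b)\leftrightarrow\varphi(a_1,b)$. ∎

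**Lemma 8.3.** *If $a$ is bad and $\alpha\in\Gamma_{\mathbb M}$ is an entry of $a$, then $az$ is bad for some $z\in\mathbb M$ with $vz=\alpha$.*

*Proof.* We first construct a canonical global type $p_\alpha$ of an element of value $\alpha$. In an elementary extension of $\mathbb M$, take a constant $c>C_{\mathbb M}$ and a top chain $(x_n)$ over $\mathbb M$. Their joint type over $\mathbb M$ is unique, by Step A, Lemmas 2.4 and 7.1, and model completeness. For $f\in\mathbb M^{>0}$ with $vf=\alpha$, put
$$p_\alpha=\operatorname{tp}\big(fc(1+x_0^{-1})\,/\,\mathbb M\big).$$

We check that this does not depend on $f$. Any other choice has the form $fc_0(1+\eta)$, with $c_0\in C_{\mathbb M}^{>0}$ and $\eta\in\mathfrak o_{\mathbb M}$. The factor $c_0$ is absorbed into $c$. Also
$$(1+\eta)(1+x_0^{-1})=1+\tilde x_0^{-1},\qquad\text{where }\ \tilde x_0=\frac{x_0}{1+\eta+\eta x_0}.$$
So it suffices to extend $\tilde x_0$ to a top chain.

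Let $\mathfrak n$ be the set of elements that are $\preceq$ some element of $\mathfrak o_{\mathbb M}$. It is closed under multiplication by each $x_n^{\pm1}$, and $\tilde x_0=x_0(1+\eta_0)$ with $\eta_0\in\mathfrak n$. By Fact 2.1(4), the equations
$$(x_{n+1}\eta_{n+1})'=(1+\eta_n)^\dagger$$
can be solved successively in both directions, with $x_{n+1}\eta_{n+1}\asymp\eta_n$. All $\eta_n$ then lie in $\mathfrak n$, and $\tilde x_n=x_n(1+\eta_n)$ is the required top chain.

Consequently, each automorphism $\pi$ of $\mathbb M$ sends $p_\alpha$ to $p_{\pi\alpha}$. Let $(a_i)$ witness that $a$ is bad, and let $\alpha_i$ be the entry of $a_i$ corresponding to $\alpha$. Form the ordered product of the invariant types $p_{\alpha_i}$. That is, choose $(z_i)_{i\in\mathbb Q}$ so that $z_i$ realizes $p_{\alpha_i}$ over $b$, all the $a_j$, and all the $z_j$ with $j<i$.

For increasing indices $i_1<\dots<i_n$, the type of $(a_{i_k}z_{i_k})_k$ is determined by that of $(a_{i_k})_k$. This holds both over $\emptyset$ and over $b$. So $(a_iz_i)$ is a configuration over $b$. ∎

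**Proof of part 4 of the Main Theorem.** Suppose $T$ is not distal. Then there is a bad tuple $a$ of field elements, for some $\varphi$ and some $b\in\mathbb M$.

Choose a small model $N_0\subseteq\mathbb M$ containing $a$ and $b$. By Lemmas 8.1–8.3, we can lengthen $a$, keeping it bad, so that it contains $C_{N_0}$ and a field element of each value in $\Gamma_{N_0}$. Choose a small model $N_1\supseteq N_0$ containing the new tuple, and repeat.

After $\omega$ rounds we have a bad tuple $a$ and a model $N=\bigcup N_n$ containing $a$ and $b$. Discard the entries of $a$ in the value group, and let $G$ be the differential field generated by the remaining ones. Then $N$ is immediate over $G$. Let $(a_i)$ witness that $a$ is bad.

The derivation of $\mathbb M$ is small, since $s0>0$. By Fact 2.1(8), each automorphism of $\mathbb M$ extends to an elementary self-embedding of $\mathbb M^{\rm nl}\equiv\mathbb T$. So $(a_i)$ is also a configuration over $b$ in $\mathbb M^{\rm nl}$. Since $\mathbb T$ is distal, $a_1b$ and $a_0b$ have the same quantifier-free type.

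This gives an embedding $G\langle b\rangle\to\mathbb M$ sending $a_1b$ to $a_0b$. It extends to $N$ by Lemma 2.3, and the extension is elementary by model completeness. Thus $\varphi(a_1,b)\leftrightarrow\varphi(a_0,b)$, a contradiction.

So $T$ is distal. It is NIP by [GK, Proposition 2.8]. ∎
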